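\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\renewcommand{\thethm}{\thesection.\Alph{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{exsnonum}{Examples}
\newtheorem*{qssnonum}{Questions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Lagrangian submanifolds with prescribed fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}\label{S:Intro}

This paper concerns the fundamental groups of closed Lagrangian submanifolds of $\C^n$ and $\CP^n$.

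In each of the two spaces there is one restriction that holds without further hypotheses. By Gromov's theorem~\cite{Gr}, a closed Lagrangian $L\subset\C^n$ has $H^1(L;\R)\neq0$. In $\CP^n$ the group $H_1(L;\Z)$ may be finite, but it cannot vanish~\cite{Se,BCi}.

Lagrangians with finite first homology do not fit into a Darboux chart, and Biran~\cite{Bi} found that they can be very rigid. Extending work of Seidel~\cite{Se}, he proved that if $L\subset\CP^n$ and $2H_1(L;\Z)=0$, then $L$ has the $\Z_2$-cohomology groups of $\RP^n$. After further work by Biran and Cornea~\cite{BCo} and Damian~\cite{Da1}, Konstantinov and Smith~\cite{KS} showed that such an $L$ is homotopy equivalent to $\RP^n$. Iriyeh~\cite{Iy} obtained homological rigidity results for $3$-torsion in a few special dimensions. These results raise the question of how far the first homology of a Lagrangian controls the rest of its topology.

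We show that in high dimensions the two restrictions above are nearly all that can be said about the fundamental group. In $\C^n$, Gromov's condition is the only one, even for monotone Lagrangians. In $\CP^n$, the rigidity found by Biran is confined to torsion of small order.

\subsection{Lagrangian submanifolds of $\C^n$}
Lagrangian submanifolds are assumed to be closed and connected, except for linear subspaces and local models. Recall that $L\subset(W,\omega)$ is \emph{monotone} if $\omega=\kappa\mu$ on $\pi_2(W,L)$ for some $\kappa>0$, where $\mu$ is the Maslov index. The positive generator of the image of $\mu$ is the minimal Maslov number $N_L$.

\begin{mainthm}\label{T:Cn}
There is a constant $C$ with the following property. Let $G$ be a finitely presented group, $\phi:G\to\Z$ an epimorphism, $N\geq2$ an even integer and $n\geq CN$. Then there are an orientable monotone Lagrangian submanifold $L\subset\C^n$ and an isomorphism $\pi_1(L)\cong G$ under which the Maslov class of $L$ becomes $N\phi$.

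In particular, for $n\geq 2C$, a group is the fundamental group of a Lagrangian submanifold of $\C^n$ if and only if it is finitely presented and has infinite abelianization.
\end{mainthm}

The dimension does not depend on $G$. Earlier constructions give groups of special forms. Groups $G'\times\Z$ come from the product construction of Audin, Lalonde and Polterovich~\cite{ALP}. Groups with a free factor $\Z$ come from Lagrangian surgery~\cite{Po1,EEMS}, which in general does not give monotone Lagrangians. We have not found the last assertion of Theorem~\ref{T:Cn} in the literature, although it makes no mention of monotonicity.

The known theorems on monotone Lagrangians point in the opposite direction. An orientable monotone Lagrangian in $\C^3$ is the product of a circle and a surface~\cite{EK,Da2}. The fundamental group of an orientable aspherical one in $\C^n$ contains a non-trivial element whose centralizer has finite index~\cite{Da1}; see also~\cite{Fu,Ir}. Theorem~\ref{T:Cn}, applied to a free group of rank two, gives monotone Lagrangians which have no such element and do not fibre over the circle.

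\subsection{Lagrangian submanifolds of $\CP^n$}

\begin{mainthm}\label{T:CPn}
There is a constant $k_0$ with the following property. Let $G$ be a finitely presented group which has an epimorphism onto $\Z_k$, where $k\geq k_0$. Then for every sufficiently large $t$ there is an orientable monotone Lagrangian submanifold $L\subset\CP^{kt-1}$ with $\pi_1(L)\cong G$ and $N_L=2t$. Moreover, $L$ is displaceable by a Hamiltonian isotopy.
\end{mainthm}

Thus the question whether a finitely presented group $G$ is the fundamental group of a Lagrangian in some $\CP^n$, $n\geq1$, now stands as follows. If $2H_1(G;\Z)=0$, the only possibility is $G=\Z_2$, by the results quoted above. If $H_1(G;\Z)$ is infinite, or finite of exponent at least $k_0$, then $G$ occurs. Only the finitely many exponents between $3$ and $k_0-1$ remain undecided.

\begin{exsnonum}
Fix $k\geq k_0$ and let $G'$ be any finitely presented perfect group. Then $G'\times\Z_k$ and $G'*\Z_k$ are fundamental groups of Lagrangians with $H_1(L;\Z)=\Z_k$. Such a Lagrangian can therefore have an infinite fundamental group, or one with unsolvable word problem. Since $H_2(L)$ surjects onto $H_2(\pi_1(L))$, the second Betti number of a Lagrangian in projective space is not bounded in terms of its finite first homology.
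\end{exsnonum}

Monotone Lagrangians in $\CP^n$ with complicated topology were constructed by Oganesyan~\cite{Og}, by toric methods. His examples fibre over tori.

\subsection{Wide and narrow Lagrangians}
A monotone Lagrangian with $N_L\geq2$ is \emph{narrow} if its Floer homology $HF(L,L)$ over $\Z_2$ vanishes, and \emph{wide} if $HF(L,L)\cong H^*(L;\Z_2)$. Biran and Cornea~\cite{BCo} conjectured that one of the two always holds. The simplest case of our construction gives a counterexample in projective space.

\begin{mainthm}\label{T:wide}
For every sufficiently large $n\equiv4\pmod{10}$ there is a monotone Lagrangian submanifold $L\subset\CP^n$ with $N_L=5$ which is neither wide nor narrow.
\end{mainthm}

\subsection{Discussion}
The constants $C$ and $k_0$ given by the proofs are large, and we have not tried to optimize them. They cannot be dispensed with: $N_L\leq n$ for monotone $L\subset\C^n$ when $n\geq2$~\cite{Oh}, and $k_0\geq3$ by~\cite{KS}.

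\begin{qssnonum}
\begin{enumerate}
\item What is the least possible value of $k_0$? In particular, is there a rigidity theorem for $3$-torsion in all dimensions?
\item In Theorem~\ref{T:CPn} the dimension depends on $G$. Is this necessary when $k$ is fixed?
\end{enumerate}
\end{qssnonum}

\subsection{Methods and ideas}
The proofs of Theorems~\ref{T:Cn} and~\ref{T:CPn} use no holomorphic curves. The building blocks are known: Biran's circle bundle $\Gamma\subset\C^N$ over $\RP^{N-1}$, the product construction of~\cite{ALP}, and Lagrangian surgery.

We first build a monotone Lagrangian $F$ with free fundamental group. To impose relations we perform surgery between a stabilization of $F$ and a thin copy of $S^q\times\Gamma$. The two meet along a surface times a sphere, and the surface runs along all the relators. This requires $\Gamma$ to be small compared with the Darboux charts in which $F$ is flat. On the other hand, monotonicity fixes the size of $\Gamma$ relative to $F$.

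These demands are reconciled by giving the generators of $\pi_1(F)$ the Maslov indices $KN$ and $(K+1)N$. The geometry of $F$ is bounded independently of $K$, whereas $\Gamma$ has area $1/K$. The complexity of the presentation affects the size of the result in five complex coordinates only. For Theorem~\ref{T:CPn} we coil these five directions into a ball of bounded radius and large dimension, and place the result near a projective line.

\subsection*{Organization of the paper}
Section~\ref{S:Blocks} describes the building blocks. Section~\ref{S:Free} constructs $F$, and Section~\ref{S:Relations} imposes the relations. Section~\ref{S:Embeddings} contains two symplectic embedding lemmas. The main theorems are proved in Section~\ref{S:Proofs}.

\section{Constructions of Lagrangian submanifolds}\label{S:Blocks}

We use the form $\omega=\sum dx_j\wedge dy_j$ on $\C^m$, and write $B^{2m}(r)$ for the closed ball of radius $r$. A constant is \emph{absolute} if it depends on none of the data, and in particular on no dimension. A Lagrangian $L\subset W$ is \emph{$\kappa$-monotone} if $\omega=\kappa\mu$ on $\pi_2(W,L)$. The area and Maslov index of a loop on a Lagrangian in $\C^m$ are those of a disc bounding it.

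\subsection{Circle bundles}
For a linear Lagrangian subspace $P\subset\C^N$ and $\alpha>0$ put
\[
\Gamma(P,\alpha)=\{e^{is}p \mid s\in\R,\ p\in P,\ \pi|p|^2=2\alpha\}.
\]
This is the Lagrangian circle bundle over $\RP^{N-1}$ in the sense of~\cite{Bi}; it also appears in~\cite{Po2}. It meets $P$ cleanly along a sphere $S^{N-1}$. For $N\geq3$ its fundamental group is $\Z$, with a generator of area $\alpha$ and Maslov index $N$.

\subsection{Doubling}
The next lemma is a quantitative form of the product construction of~\cite{ALP}, for the Whitney sphere.

\begin{lem}\label{L:double}
Let $F\subset\C^m$ be a Lagrangian submanifold and $v\in\C^m$ a vector with $F\cap(F+v)=\emptyset$. Suppose that $|v|\leq b$ and that $|\omega(v,z)|\leq b^2$ for all $z\in F$. Let $\Omega\subset\R^q$, $q\geq2$, be a compact convex domain with smooth boundary. Then there is a Lagrangian submanifold $D(F)\subset\C^q\times\C^m$, diffeomorphic to $S^q\times F$, such that:
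\begin{enumerate}
\item The points $(x+iy,z)\in D(F)$ with $x\in\Omega$ form the set $\Omega\times\bigl(F\cup(F+v)\bigr)$.
\item Every $(x+iy,z)\in D(F)$ satisfies $\dist(x,\Omega)\leq b$, $|y|\leq18b$ and $z\in F+[0,1]v$.
\item For $x\in\Omega$, the inclusion $\{x\}\times F\subset D(F)$ induces an isomorphism of fundamental groups which preserves areas and Maslov indices.
\end{enumerate}
\end{lem}

We call $D(F)$ the \emph{double of $F$ over $\Omega$}. After a unitary change of coordinates, $\R^q$ may be replaced by any linear Lagrangian subspace of $\C^q$.

\begin{proof}
Fix once and for all two smooth functions. The first, $g:\R\to[0,1]$, equals $1$ on $(-\infty,-\frac12]$ and $0$ on $[\frac12,\infty)$, and has $|g'|\leq2$. The second, $\chi:[0,\infty)\to\R$, has $-2\leq\chi'<0$ on $(0,\infty)$ and $\chi(1)=-\frac12$, and $\chi-1$ vanishes to infinite order at $0$. The function $f(x)=\chi(\dist(x,\Omega)/b)$ is smooth, equals $1$ on $\Omega$, and has no critical points outside $\Omega$.

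Put $c=8b^2$ and $h(z)=\omega(v,z)$. Consider the compact set
\[
Z=\{(x,u,z)\in\R^q\times\R\times F\mid f(x)=u^2-g'(u)h(z)/c\}
\]
and the map
\[
j:Z\to\C^q\times\C^m,\qquad j(x,u,z)=\bigl(x-icu\nabla f(x),\ z+g(u)v\bigr).
\]
Since $|g'h/c|\leq\frac14$, a point of $Z$ with $x\in\Omega$ has $|u|>\frac12$, and hence $u=\pm1$. At every other point $\nabla f\neq0$. So $Z$ is a regular level set. It stays regular when the term $g'h/c$ is scaled down to zero, and therefore
\[
Z\cong\{f(x)=u^2\}\times F\cong S^q\times F .
\]

We have $j^*\omega=du\wedge(c\,df+g'\,dh)$, which vanishes by the equation of $Z$. If $x\notin\Omega$, then $j(x,u,z)$ determines $x$, then $u$, and then $z$. If $x\in\Omega$, the two possibilities $u=\pm1$ have images in the disjoint sets $\Omega\times F$ and $\Omega\times(F+v)$. Hence $j$ is injective. A vector in the kernel of $dj$ has $dx=0$. It also has $du=0$, outside $\Omega$ because $\nabla f\neq0$, and over $\Omega$ by the equation of $Z$. So $j$ is an embedding.

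Put $D(F)=j(Z)$. Properties (1) and (3) are now clear. For (2), note that $f\geq-\frac14$ and $u^2\leq\frac54$ on $Z$, and that $|\nabla f|\leq2/b$.
\end{proof}

\subsection{Surgery}
We use the extension of Polterovich's surgery~\cite{Po1} to clean intersections; see~\cite{MW}.

\begin{lem}\label{L:surgery}
Let $L$ and $T$ be $\kappa$-monotone Lagrangian submanifolds of a simply connected symplectic manifold $W$. Suppose they meet cleanly along a connected submanifold $J$ of codimension at least $3$ in $L$. Then there is a $\kappa$-monotone Lagrangian submanifold $L\#T$, equal to $L\cup T$ outside an arbitrarily small neighbourhood of $J$, whose fundamental group is the pushout of
\[
\pi_1(L)\longleftarrow\pi_1(J)\longrightarrow\pi_1(T).
\]
\end{lem}

\begin{proof}
Near $J$ we may identify $W$ with $T^*L$ and $T$ with the conormal bundle of $J$~\cite{Pz}. Choose a metric on $L$. Let $(a(s),a^*(s))$ be an embedded curve in the closed positive quadrant which comes in along one axis, leaves along the other, and rounds off the corner near the origin. For each unit normal vector $\nu$ of $J$, take the point $\exp(a(s)\nu)$ and the covector there which is dual to $a^*(s)$ times the velocity of this geodesic. These covectors form a handle on which the Liouville form equals $a^*\,da$, so the handle is Lagrangian. It joins the complements of tubular neighbourhoods of $J$ in $L$ and in $T$ along the normal sphere bundle.

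The formula for $\pi_1$ follows from van Kampen's theorem and the assumption on the codimension. The homomorphism $\omega-\kappa\mu$ vanishes on $\pi_2(W)$, so it descends to $\pi_1(L\#T)$. This group is generated by conjugates of loops in $L$ and in $T$ which avoid the handle, and $\omega-\kappa\mu$ vanishes on these.
\end{proof}

\section{Lagrangians with free fundamental group}\label{S:Free}

\subsection{The construction}
Write $\C^m=\C^{N_0}\times\C^{N_1}\times\C^q$. We call the first coordinate of $\C^q$ the \emph{long coordinate}. The group $O(N_0-1)\times O(N_1-1)\times O(q-1)$ acts on $\C^m$, fixing the first coordinate of each factor.

\begin{prop}\label{P:free}
There are absolute constants $\rho_0,C_0>0$ with the following property. For all $N_0,N_1,q\geq5$, $\alpha_0,\alpha_1\in[1,2]$ and $r\geq1$ there is a Lagrangian submanifold $F\subset\C^m$ such that:
\begin{enumerate}
\item $\pi_1(F)$ is free on generators $g_0,\dots,g_r$. The loop $g_0$ has area $\alpha_0$ and Maslov index $N_0$. The others have area $\alpha_1$ and Maslov index $N_1$.
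\item On $F$, the vector of all coordinates other than the long one has norm at most $C_0$.
\item $F$ is invariant under $O(N_0-1)\times O(N_1-1)\times O(q-1)$. The Lagrangians for smaller values of $N_0,N_1,q$ are its intersections with coordinate subspaces, and the inclusions preserve the generators $g_j$.
\item $\dist(p'-p,T_pF)\leq|p'-p|^2/(2\rho_0)$ for all $p,p'\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
Write points of $\C^m$ as $(z',z'',w)$, and let $e$ be the first basis vector of $\R^q$. For $l=0,1$ put $\Gamma_l=\Gamma(\R^{N_l},\alpha_l)$ and $v_l=(3i,0,\dots,0)\in\C^{N_l}$. The set $\Gamma_l$ lies on a sphere of radius $\varrho_l<\frac32$, so $\Gamma_l+v_l$ misses both $\Gamma_l$ and $\R^{N_l}$. Lemma~\ref{L:double} applies with $b=3$.

Let $T$ be the double of $\Gamma_1$ over the ball of radius $2$ in $\R^{N_0}\times i\R^q$. It lies in the interior of $B^{2m}(100)$. Put $T_j=T+300je$ for $1\leq j\leq r$. Let $\Omega\subset\R^{N_1}\times\R^q$ be the solid cylinder of radius $100$ about the segment from $0$ to $300(r+1)e$, completed to a smooth convex domain by two fixed rotationally symmetric caps. Let $L_0$ be the double of $\Gamma_0$ over $\Omega$.

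A point of $L_0\cap T_j$ has $\re(z'',w)\in\Omega$. Hence $z''$ and $w$ are real, and $z'\in\Gamma_0\cup(\Gamma_0+v_0)$. It follows that $|(\re z',\im w)|<2$, so the point also lies in the part of $T_j$ described by Lemma~\ref{L:double}(1). Thus $z'$ is real, $w=300je$, and $z''\in\Gamma_1\cup(\Gamma_1+v_1)$. Therefore
\[
L_0\cap T_j=(\Gamma_0\cap\R^{N_0})\times(\Gamma_1\cap\R^{N_1})\times\{300je\}.
\]
This is a clean intersection along $S^{N_0-1}\times S^{N_1-1}$. We let $F$ be the result of surgery along these $r$ submanifolds. Then (1) follows from van Kampen's theorem, and (2) from Lemma~\ref{L:double}(2).

To obtain (3) we choose the handles symmetrically. Consider the map
\[
(\zeta_0,\zeta_1,w;u_0,u_1)\mapsto(\zeta_0u_0,\ \zeta_1u_1,\ w+300je),
\]
where $u_l\in S^{N_l-1}\subset\R^{N_l}$ and $\zeta_l\in\C$ is near $\varrho_l$. It is an embedding, and it pulls $\omega$ back to the standard form of $\C^2\times\C^q$. The two sheets correspond to
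\[
\{|\zeta_0|=\varrho_0\}\times\R\times\R^q
\qquad\text{and}\qquad
\R\times\{|\zeta_1|=\varrho_1\}\times i\R^q .
\]
Area-preserving coordinates near $\varrho_0$ and $\varrho_1$ turn these into $\R^{q+2}$ and $i\R^{q+2}$. We use the handle $\{(a(s)+ia^*(s))u\mid u\in S^{q+1}\}$, for a fixed small curve $(a,a^*)$ as in Lemma~\ref{L:surgery}. These choices are independent of $j$ and of the dimensions, and can be made smoothly in $(\alpha_0,\alpha_1)$. The formulas for the doubles are symmetric and compatible with restriction as well. This gives (3).

It remains to prove (4). In each factor, the real and imaginary parts of $p$ and $p'$ span at most four dimensions. By (3) we may therefore assume that $N_0=N_1=q=5$. If $|p-p'|\geq1$, the inequality holds for any $\rho_0\leq\frac12$. Every unit ball meets $F$ in a translate of a piece of the Lagrangian with $r=1$, so we may also assume $r=1$. We are left with a smooth family of closed embedded submanifolds of $\C^{15}$, parametrized by $[1,2]^2$. For this family (4) holds by compactness.
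\end{proof}

\subsection{Flat charts}\label{Sb:charts}
Property (4) says that $F$ has reach at least $\rho_0$ in the sense of Federer~\cite[Theorem 4.18]{Fe}. It is a standard consequence that, in a ball about any of its points whose radius is an absolute multiple of $\rho_0$, the submanifold $F$ is the graph of a $1$-Lipschitz map over its tangent space.

Fix a linear Lagrangian subspace $\Pi\subset\C^m$. Let $p\in F$, and let $E\in U(m)$ satisfy $E\Pi=T_pF$. Near the origin, $E^{-1}(F-p)$ is then a graph $\{a+iS(a)\}$, where $a,S(a)\in\Pi$ and $|S(a)|\leq|a|$. The derivative of $S$ is symmetric because $F$ is Lagrangian. Put
\begin{equation}\label{eq:chart}
\psi_{p,E}(a+ia')=p+E\bigl(a+ia'+iS(a)\bigr),\qquad a,a'\in\Pi .
\end{equation}
Thus there is an absolute constant $\rho>0$ such that $\psi_{p,E}$ is a symplectic embedding of $B=B^{2m}(\rho)$ into the ball of radius $2\rho$ about $p$, and
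\[
\psi_{p,E}^{-1}(F)=\Pi\cap B .
\]
This chart depends smoothly on $(p,E)$.

\section{Imposing relations}\label{S:Relations}

\subsection{The setting}\label{Sb:setting}
Fix an absolute integer $K\geq3$ such that
\begin{equation}\label{eq:K}
22b<\rho,\qquad\text{where } b=3/\sqrt{\pi K},
\end{equation}
and put $\alpha=1/K$. Let $t,r\geq1$ and $m\geq(4K+2)t+5$. Let $F\subset\C^m$ be given by Proposition~\ref{P:free} with
\[
N_0=2Kt,\quad N_1=2(K+1)t,\quad \alpha_0=K\alpha,\quad\alpha_1=(K+1)\alpha .
\]
Define $\deg:\pi_1(F)\to\Z$ by $\deg g_0=K$ and $\deg g_j=K+1$ for $j\geq1$. A loop $\gamma$ has area $\alpha\deg\gamma$ and Maslov index $2t\deg\gamma$. So $F$ is orientable and $\kappa$-monotone, with $\kappa=\alpha/(2t)$.

We place $F$ in an ambient manifold $M$ which depends on an integer $k\geq0$. For $k=0$ we take $M=\C^m$, and congruence modulo $k$ means equality.

For $k>0$ we assume
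\begin{equation}\label{eq:k}
k\geq4K+4,\qquad k\alpha>2\pi(C_0+3\rho)^2,\qquad t\geq5,\qquad m=kt-5 .
\end{equation}
Add a coordinate $z_0$ to the coordinates $z_1,\dots,z_m$ of $\C^m$, and assign weights $c_j$ as follows. Give weight $0$ to $t-4$ coordinates, including the long one. Give weight $2$ to $t$ coordinates, and weight $1$ to the rest, including $z_0$ and $z_1$. Then $\sum c_j=kt$. Let
\[
M=\Bigl\{(z_0,\dots,z_m)\Bigm|\pi\sum c_j|z_j|^2=k\alpha,\ (z_0,z_1)\neq0\Bigr\}\Big/S^1
\]
be the symplectic reduction by the circle action with these weights. It retracts onto the sphere $\{z_2=\dots=z_m=0\}$, which has area $k\alpha$ and first Chern number $kt$.

The open set $\{z_0\neq0\}$ is symplectomorphic to $\{\pi\sum_{j\geq1}c_j|z_j|^2<k\alpha\}\subset\C^m$. By~\eqref{eq:k} it contains the convex set $\mathcal Z$ on which the coordinates other than the long one have norm at most $C_0+2\rho$. In particular $F\subset M$, and $F$ is $\kappa$-monotone in $M$.

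The group $SU(2)$ acts on $M$ through the coordinates $(z_0,z_1)$. Its circle $\sigma_s=\operatorname{diag}(e^{-2\pi is},e^{2\pi is})$, $s\in\R/\Z$, acts on $\{z_0\neq0\}$ by unitary matrices whose determinant has winding number $kt$.

\subsection{The main construction}

\begin{prop}\label{P:relations}
Let $\gamma_1,\dots,\gamma_h\in\pi_1(F)$, and let $e_1,\dots,e_h$ be integers with $\deg\gamma_j\equiv e_j\pmod k$. Then there is a $\kappa$-monotone Lagrangian submanifold $L\subset\C^4\times M$ with
\[
\pi_1(L)=\langle g_0,\dots,g_r,\tau\mid\gamma_j=\tau^{e_j},\ 1\leq j\leq h\rangle .
\]
Each $g_j$ bounds a disc of Maslov index $2t\deg g_j$, and $\tau$ bounds a disc of Maslov index $2t$. In particular $N_L=2t$ and $L$ is orientable.
\end{prop}

\begin{proof}
On the domain of the charts~\eqref{eq:chart} we use the splitting $\C^m=\C^{m-2t}\times\C^t\times\C^t$, with points $z=(z^1,z^2,z^3)$. Put
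\[
P=\{(u,\bar u)\mid u\in\C^t\},\qquad \Pi=i\R^{m-2t}\times P,
\]
\[
A_s(z)=(z^1,z^2,e^{2\pi is}z^3),\qquad H(z)=\pi|z^3|^2 .
\]

\smallskip\noindent\emph{Step 1. A family of charts.}
Let $Y\subset\R^3$ be the boundary of a handlebody of genus $h$, and let $U$ be a bounded open regular neighbourhood of the handlebody. The group $\pi_1(U)$ is free on generators $l_1,\dots,l_h$, and $\pi_1(Y)\to\pi_1(U)$ is onto. Choose smooth maps $\gamma:U\to F$ and $\theta:U\to\R/\Z$ which send $l_j$ to $\gamma_j$ and to $e_j$ respectively.

Since $F$ is orientable and $U$ retracts onto a graph, there is a smooth map $E:U\to U(m)$ with $E(x)\Pi=T_{\gamma(x)}F$. Put
\[
\psi_x=\psi_{\gamma(x),E(x)}\circ A_{-\theta(x)}:B\to M .
\]
Then
\begin{equation}\label{eq:preimage}
\psi_x^{-1}(F)=A_{\theta(x)}\Pi\cap B\qquad(x\in U).
\end{equation}

We claim that this family of symplectic embeddings is homotopic to a constant family. First scale the map $S$ in~\eqref{eq:chart} down to zero, and then move the centre $\gamma(x)$ linearly to the origin. The images stay in $\mathcal Z$. We are left with the unitary maps $E(x)A_{-\theta(x)}$, whose determinant has winding number $t(\deg\gamma_j-e_j)$ along $l_j$.

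If $k=0$ these numbers vanish, so the family is null-homotopic in $U(m)$. If $k>0$ they are multiples of $kt$. The family is then homotopic in $U(m)$ to $\sigma_{\vartheta(x)}$ for some $\vartheta:U\to\R/\Z$, and this last family is null-homotopic in $SU(2)$. The claim follows.

We cut off this homotopy near $\partial U$ and shrink $U$ slightly. This gives a smooth family of symplectic embeddings $\psi_x:B\to M$, defined for all $x\in\R^3$ and unchanged for $x\in U$.

\smallskip\noindent\emph{Step 2. Suspension of the family.}
Put $\Psi(x,z)=\psi_x(z)$. The closed form $\Psi^*\omega-\omega$ on $\R^3\times B$ vanishes on each fibre $\{x\}\times B$. Take any primitive of it, and subtract the differential of a fibrewise primitive of that $1$-form. This gives
\[
\Psi^*\omega-\omega=d\beta,\qquad\beta=\sum_{j=1}^3\beta_j(x,z)\,dx_j .
\]
Such a form $\beta$ is unique up to adding the differential of a function of $x$. We claim that it can be chosen so that
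\begin{equation}\label{eq:beta}
\beta=(\alpha-H(z))\,d\theta\quad\text{at all points of }\
\mathcal S=\{(x,z)\mid x\in U,\ z\in A_{\theta(x)}\Pi\cap B\}.
\end{equation}

By~\eqref{eq:preimage}, $\Psi^*\omega$ restricts to zero on $\mathcal S$, while $\omega$ restricts to $dH\wedge d\theta$. So $\beta+(H-\alpha)\,d\theta$ is closed on $\mathcal S$. It vanishes on the fibres of $\mathcal S\to U$, which are balls, and hence it is the pullback of a closed form $\lambda$ on $U$. We compute the periods of $\lambda$ at $z=0$. If $\Delta$ is a disc in $\R^3$ bounding $l_j$, then
\[
\int_{l_j}\lambda=\int_{\Delta\times\{0\}}\Psi^*\omega-\alpha e_j .
\]
The disc $\Psi(\Delta\times\{0\})$ has boundary on $F$. In the trivialization $d\psi_x(0)$, its boundary loop of Lagrangian subspaces is $A_{\theta(x)}\Pi$. So its Maslov index is $2te_j$, and by monotonicity its area is $\alpha e_j$. Therefore $\lambda$ is exact. We shrink $U$ slightly again, extend a primitive of $\lambda$ to $\R^3$, and subtract its differential from $\beta$. This gives~\eqref{eq:beta}.

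Write points of $\C^4=\C^3\times\C$ as $(x+iy,\xi+i\eta)$, and regard $\beta$ as a vector in $\R^3$. Let $\ell=\Lambda\ell_0$, where $\ell_0:\R^3\to\R$ is a proper function with regular zero set $Y$, and $\Lambda$ is a large constant to be chosen. Define
\[
\Theta(x+iy,\ \xi+i\eta,\ z)=\Bigl(x+i\bigl(y+\beta(x,z)+\xi\nabla\ell(x)\bigr),\ \ \xi+i\bigl(\eta+\ell(x)\bigr),\ \ \psi_x(z)\Bigr).
\]
This is a symplectic embedding $\C^4\times B\to\C^4\times M$. Indeed, the term $\beta$ contributes $-d\beta$ to $\Theta^*\omega$, and the terms containing $\ell$ are a shear by the gradient of $\xi\ell(x)$.

\smallskip\noindent\emph{Step 3. A thin Lagrangian.}
Put $\epsilon=b/3$, so that $\pi\epsilon^2=\alpha$, and let
\[
\Gamma=\Gamma(P,\alpha)=\{(u,e^{2\pi is}\bar u)\mid|u|=\epsilon,\ s\in\R/\Z\}\cong S^{2t-1}\times S^1 .
\]
The circle factor $\tau$ has area $\alpha$ and Maslov index $2t$. If $t=1$, the other factor has area and Maslov index zero. So $\Gamma$ is $\kappa$-monotone.

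Let $v=(b,0,\dots,0)\in\C^t\times\C^t$. We have $|z^2|=|z^3|$ on $\Gamma$ and on every $A_s\Pi$, whereas $|z^2|>|z^3|$ on $\Gamma+v$. Let $\Omega\subset\R^3\times\R\times\R^{m-2t}$ be a solid ellipsoid centred at the origin, with semi-axes $b$ in the last two factors, whose interior contains $\overline U\times\{0\}\times\{0\}$. Let $T_0$ be the double of $\Gamma$ over $\Omega$. By Lemma~\ref{L:double}(2) we have $|z|\leq22b$ on $T_0$. So $T_0\subset\C^4\times B$ by~\eqref{eq:K}, and $T=\Theta(T_0)$ is a $\kappa$-monotone Lagrangian submanifold.

We now find the points of $T_0$ which $\Theta$ sends into $\R^4\times F$. At such a point $\ell(x)=-\eta$, so $|\ell(x)|\leq18b$. For large $\Lambda$ this forces $x$ into a small neighbourhood of $Y$ in $U$. By~\eqref{eq:preimage} and~\eqref{eq:beta}, the conditions on the point are then
\begin{equation}\label{eq:inter}
\eta=-\ell(x),\qquad z\in A_{\theta(x)}\Pi,\qquad
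\xi\nabla\ell(x)=(H(z)-\alpha)\nabla\theta(x)-y .
\end{equation}
The right side of the last equation is bounded independently of $\Lambda$, so $\xi=O(1/\Lambda)$. The second condition gives $\re z^1=0$. Thus for large $\Lambda$ the point $(x,\xi,\re z^1)$ lies in the interior of $\Omega$. Lemma~\ref{L:double}(1) now gives
\[
y=0,\qquad\eta=0,\qquad\im z^1=0,\qquad(z^2,z^3)\in\Gamma\cup(\Gamma+v).
\]
The set $\Gamma+v$ is excluded because $|z^2|=|z^3|$. On $\Gamma$ we have $H=\alpha$, so~\eqref{eq:inter} gives $x\in Y$ and $\xi=0$. The intersection is therefore the image under $\Theta$ of
\[
J=\{(x,\ 0,\ (0,u,e^{2\pi i\theta(x)}\bar u))\mid x\in Y,\ |u|=\epsilon\}\cong Y\times S^{2t-1}.
\]
Since $\nabla\ell\neq0$ on $Y$, and $\Gamma$ meets $P$ cleanly and is invariant under $A_s$, the same equations show after linearization that the intersection is clean.

\smallskip\noindent\emph{Step 4. Surgery.}
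Choose a ball in $\R^4$ whose interior contains the projection of $T$. Choose a vector $v'$ along the long coordinate, so large that $F+v'$ misses both $F$ and the projection of $T$ to $M$. Let $D(F)$ be the double of $F$ over this ball, formed with $v'$. It lies in $\C^4\times M$, because the long coordinate is unconstrained in $M$. It meets $T$ exactly along $\Theta(J)$, and cleanly. Put $L=D(F)\#T$, using Lemma~\ref{L:surgery}.

The map $J\to F$ is homotopic to $(x,u)\mapsto\gamma(x)$, by shrinking $u$ to zero. The map $J\to\Gamma\cong S^{2t-1}\times S^1$ is $(x,u)\mapsto(u,\theta(x))$. Hence in the pushout the group $\pi_1(S^{2t-1})$ is killed. Since $\pi_1(Y)$ surjects onto $\pi_1(U)$, the remaining relations are exactly $\gamma_j=\tau^{e_j}$.

The generators are represented by loops which avoid the handle, so they bound discs with the stated Maslov indices. Spheres have Maslov index in $2kt\Z$. It follows that $N_L=2t$, and $L$ is orientable because this number is even.
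\end{proof}

\subsection{The size of the Lagrangian}
Call the long coordinate and the four coordinates of $\C^4$ the \emph{large coordinates}. Put $C_1=C_0+3\rho$.

\begin{prop}\label{P:size}
Let $k>0$. Fix $k$, $r$, the integers $e_j$, and the words $\gamma_j$ in $g_0,\dots,g_r$. Then there is a number $R$, independent of $t\geq5$, such that $L$ can be chosen to satisfy the following two bounds. The vector of large coordinates has norm at most $R$. The vector of the remaining coordinates other than $z_0$ and $z_1$ has norm at most $C_1$.
\end{prop}

\begin{proof}
The projections of $D(F)$ and $T$ to $M$ lie in $SU(2)\cdot\mathcal Z$, and the handle is arbitrarily close to them. This gives the second bound.

For the first bound we make the choices coherently in $t$. Passing from $t$ to $t+1$ adds $k$ coordinates to $\C^m$. Each factor in each of our decompositions of $\C^m$, including the decomposition by weights, gains a fixed number of them. So we may write
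\[
\C^m=\C^{5k-5}\oplus(\C^k\otimes\R^{t-5}),
\]
with $z_1$ and the long coordinate in the first summand, in such a way that $O(t-5)$ preserves $F$ and $\Pi$ and commutes with $A_s$ and $SU(2)$. The objects for smaller values of $t$ are obtained by restriction.

Take $U$, $Y$ and $\theta$ independent of $t$, and let $\gamma$ take values in the Lagrangian $F_5$ which corresponds to $t=5$. By symmetry,
\[
T_{\gamma(x)}F=T_{\gamma(x)}F_5\oplus\bigl(Q(x)\otimes\R^{t-5}\bigr),
\]
where $Q(x)\subset\C^k$ is a Lagrangian subspace independent of $t$. Comparing $t=5$ with $t=6$ shows that $Q$ has Maslov index $2\deg\gamma_j$ along $l_j$. So $Q$ is orientable, and we can choose $E=E'\oplus(E''\otimes\mathrm{Id})$ with $E'$ and $E''$ independent of $t$.

The maps $EA_{-\theta}$ and $\sigma_\vartheta$ of Step 1 now take values in $U(5k-5)\times U(k)$. Their determinants have equal winding numbers for every $t$, and hence in each of the two factors. So the homotopy between them can be chosen in this subgroup, once for all $t$. We also use the same null-homotopy in $SU(2)$, and the same cut-off, for all $t$. The embeddings $\psi_x$ are then $O(t-5)$-equivariant and compatible with restriction.

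In particular $\psi_x(0)$ does not depend on $t$, so we can take $\beta(x,0)$ independent of $t$. The form $\beta$ is determined by its restriction to $z=0$. Hence it is $O(t-5)$-invariant and compatible with restriction. Any $z\in B$ can be moved by $O(t-5)$ into the subspace corresponding to $\min(t,5+2k)$. Therefore, for $x$ in a bounded set, $|\beta(x,z)|$ is bounded independently of $t$.

The semi-axes of $\Omega$ and the constant $\Lambda$ in Step 3 can be chosen independently of $t$ as well. So the large coordinates are bounded on $T$ independently of $t$. The ball and the vector $v'$ in Step 4 can then be chosen independently of $t$, and Lemma~\ref{L:double}(2) bounds the large coordinates on $D(F)$.
\end{proof}

\section{Two symplectic embeddings}\label{S:Embeddings}

The first lemma is an elementary relative of Guth's embeddings of polydiscs~\cite{Gu}. What matters here is that the constant does not depend on the dimension.

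\begin{lem}\label{L:coil}
There is an absolute constant $C_2$ such that, for all $R,a>0$ and all sufficiently large $s$, the product $B^2(R)\times B^{2s-2}(a)$ embeds symplectically in $B^{2s}(C_2a)$.
\end{lem}

\begin{proof}
We may take $a=1$. A linear area-preserving map takes $B^2(R)$ into $[-R^2,R^2]\times[-1,1]$. Let $\mathbf e_1,\dots,\mathbf e_s$ be the standard basis of $\R^s$. Take the polygonal path with vertices $c\mathbf e_1,\dots,c\mathbf e_s$, and round all its corners in the same way. Non-adjacent edges are at distance at least $c$. So for a large absolute constant $c$ the resulting curve has curvature at most $\frac12$, and its normal tube of radius $1$ is embedded. Its length tends to infinity with $s$.

Arc length and a parallel normal frame give, for large $s$, an embedding
\[
j:[-R^2,R^2]\times\{x'\in\R^{s-1}\mid|x'|\leq1\}\to\R^s
\]
with $|j|\leq c+1$ and $\|(dj)^{-1}\|\leq2$. Its cotangent lift $x+iy\mapsto j(x)+i\,((dj_x)^{-1})^{\mathsf T}y$ is the required embedding, with $C_2=c+5$.
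\end{proof}

For $t\geq4$, $s\geq2$ and $A>0$, let the circle act on $(\C^2\setminus0)\times\C^t\times\C^t\times\C^s$ with weights $1,0,2,1$ on the four factors. Let $W$ be the reduction at level $A$, normalized as in Section~\ref{Sb:setting}. Write $w$ for the vector formed by the last three factors.

\begin{lem}\label{L:line}
There is an absolute constant $\delta>0$ such that $\{|w|\leq\delta\sqrt A\}\subset W$ embeds symplectically in $\CP^{2t+s+1}$, scaled so that lines have area $A$. The sphere $\{w=0\}$ is mapped to a line, and the image is displaceable by a Hamiltonian isotopy.
\end{lem}

\begin{proof}
We may take $A=1$. A neighbourhood of $\{w=0\}$ is a disc bundle $(S^3\times\{|w|\leq\delta_0\})/S^1$, for an absolute $\delta_0$. A neighbourhood of a line in $\CP^{2t+s+1}$ has the same description, with all weights equal to $1$. For $(p,q)\in S^3$, the unitary map
\[
(w_1,w_2,w_3)\mapsto(pw_1+\bar qw_2,\ qw_1-\bar pw_2,\ w_3)
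\]
intertwines the two circle actions. It identifies the two disc bundles, and the two symplectic forms then agree at all points of the zero section.

Apply Moser's argument, using linear interpolation of the forms and the primitive given by the radial homotopy. Everything is equivariant under $U(t)\times U(s)$ and compatible with restriction to smaller values of $t$ and $s$. A point together with a tangent vector can be moved by this group into the part corresponding to $(t,s)=(4,2)$. So the interpolated forms are non-degenerate within the same radius as in that case. Likewise the Moser flow exists up to time one, and obeys the same bounds, within the same radius as in that case. This gives an absolute $\delta$.

After decreasing $\delta$, the image lies in the set where the first two homogeneous coordinates carry more than half of the squared norm. A permutation of the coordinates displaces this set, and $PU(2t+s+2)$ is a connected group of Hamiltonian diffeomorphisms.
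\end{proof}

\section{Proof of the main results}\label{S:Proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Cn}}]
Choose $a\in G$ with $\phi(a)=1$. Multiplying generators by powers of $a$, we find generators $b_1=a,b_2,\dots,b_r$ of $G$ with $\phi(b_j)=1$ for all $j$.

Put $k=0$, $t=N/2$ and $m=n-4$. The condition $m\geq(4K+2)t+5$ of Section~\ref{Sb:setting} holds if $n\geq(2K+6)N$, so we take $C=2K+6$. Define
\[
\varpi:\pi_1(F)\to G,\qquad\varpi(g_0)=a^K,\qquad\varpi(g_j)=a^Kb_j\quad(j\geq1).
\]
This homomorphism is onto, since $\varpi(g_0^{-1}g_j)=b_j$, and it satisfies $\phi\circ\varpi=\deg$. As $G$ is finitely presented, the kernel of $\varpi$ is normally generated by finitely many elements $\gamma_2,\dots,\gamma_h$. They have degree zero.

Apply Proposition~\ref{P:relations} with $\gamma_1=g_0^{-1}g_1$, $e_1=1$, and $e_j=0$ for $j\geq2$. The first relation eliminates the generator $\tau$, and the others give $\pi_1(L)\cong G$. The Maslov class agrees with $N\phi$ on the generators.

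For the last assertion, the fundamental group of a closed manifold is finitely presented, and the condition on the abelianization is necessary by Gromov's theorem.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:CPn}}]
Choose $k_0$ so that every $k\geq k_0$ satisfies the first two inequalities of~\eqref{eq:k}, as well as
\begin{equation}\label{eq:k0}
C_1+C_2^5C_1\leq\delta\sqrt{k/K}.
\end{equation}
All constants here are absolute, and hence so is $k_0$.

Let $\phi:G\to\Z_k$ be an epimorphism. Define $\varpi$, the words $\gamma_j$ and the integers $e_j$ exactly as in the previous proof. Now $\phi\circ\varpi$ is the reduction of $\deg$ modulo $k$, so $\deg\gamma_j\equiv e_j\pmod k$. For every $t\geq5$, Proposition~\ref{P:relations} gives an orientable monotone Lagrangian $L\subset\C^4\times M$ with $\pi_1(L)\cong G$ and $N_L=2t$.

The manifold $\C^4\times M$ is the manifold $W$ of Lemma~\ref{L:line}, with $s=(k-2)t-2$ and $A=k/K$. It splits symplectically as $V\times\C^t$, where $\C^t$ consists of the coordinates of weight zero. These include the five large coordinates. Let $V'\subset V$ be the disc bundle on which the coordinates other than $z_0$ and $z_1$ have norm at most $C_1$. By Proposition~\ref{P:size},
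\[
L\subset W'=V'\times B^2(R)^5\times B^{2t-10}(C_1),
\]
with $R$ independent of $t$.

For large $t$, five applications of Lemma~\ref{L:coil} embed $W'$ in $V'\times B^{2t}(C_2^5C_1)$. By~\eqref{eq:k0} and Lemma~\ref{L:line}, this set embeds in $\CP^{kt-1}$ with displaceable image.

The spaces $W'$, $W$ and $\CP^{kt-1}$ are simply connected, and both maps $W'\to W$ and $W'\to\CP^{kt-1}$ induce isomorphisms on $\pi_2$. Hence they induce isomorphisms on $\pi_2(\,\cdot\,,L)$, which preserve areas and Maslov indices. So $L$ is monotone in $\CP^{kt-1}$, with $N_L=2t$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:wide}}]
Normalize lines to have area $1$. The complement of a coordinate hyperplane in $\CP^n$ is symplectomorphic to the open ball of radius $1/\sqrt\pi$, and $\RP^n$ meets it in its real part. The Lagrangian $\RP^n$ is $\kappa$-monotone with $\kappa=1/(2n+2)$.

Let $\Gamma=\Gamma(\R^5,5\kappa)$. It is $\kappa$-monotone and lies on a sphere of radius $\epsilon=\sqrt{10\kappa/\pi}$. Let $T$ be its double, formed with $v=(3i\epsilon,0,0,0,0)$ and $b=3\epsilon$, over the ball of radius $b$ in $i\R^{n-5}$. For large $n$, the Lagrangian $T$ lies in the above ball. By Lemma~\ref{L:double}(1) it meets $\RP^n$ cleanly, along the sphere $S^4=\Gamma\cap\R^5$. Put $L=\RP^n\#T$. By Lemma~\ref{L:surgery} it is monotone, and $N_L=\gcd(5,n+1)=5$.

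The sphere $S^4$ is unknotted in a ball in $\RP^n$. So $L$ is the connected sum of $\RP^n$ and a manifold $T'$ obtained from $T\cong S^{n-5}\times\Gamma$ by ordinary surgery on $S^4$. The total $\Z_2$-Betti number of $T$ is $8$. The sphere is non-zero in $H_4(T;\Z_2)$ and lies far below the middle dimension, so the total Betti number of $T'$ is $6$. Therefore
\[
\dim H^*(L;\Z_2)=(n+1)+6-2=n+5 .
\]

We use two facts about monotone Lagrangians $L\subset\CP^n$ with $N_L\geq2$. First, $HF(L,L)$ is the homology of a $\Z/N_L$-graded complex generated by the critical points of a Morse function on $L$~\cite{Oh}. Second, the hyperplane class acts by isomorphisms $HF^i(L,L)\to HF^{i+2}(L,L)$~\cite{BCo}; this periodicity goes back to~\cite{Se}.

By the first fact $\dim HF(L,L)\equiv n+5\pmod2$. This number is odd, so $L$ is not narrow. By the second fact the five graded pieces of $HF(L,L)$ have equal dimension, so $\dim HF(L,L)$ is divisible by $5$. Since $n+5\equiv4\pmod5$, the Lagrangian $L$ is not wide.
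\end{proof}

\end{document}
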